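\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=3.2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Perfect powers in polynomial products]{Perfect powers in products of consecutive polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

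\subjclass[2020]{11D41 (11N32, 11D45, 11R44)}

\begin{abstract}
We show that $f(1)f(2)\cdots f(N)$ is a non-zero square for only finitely many $N$, for every integer polynomial $f$ of odd degree. It is a perfect power for only finitely many $N$ if $f$ is irreducible of degree at least three, with doubly transitive Galois group. The proof uses a determinant argument to show that the roots of a polynomial congruence cannot cluster as the modulus runs over the primes in a short interval.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\in\ZZ[X]$ be a non-constant polynomial that does not vanish at any positive integer. We ask whether the product
\[
F(N)=f(1)f(2)\cdots f(N)
\]
can be a perfect power for infinitely many $N$. Our answer is phrased in terms of the Galois group $G$ of the splitting field of $f$. For $\sigma\in G$, write $\fix(\sigma)$ for the number of roots of $f$ fixed by $\sigma$, counted with multiplicity, and put
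\[
\kappa(f)=\gcd\{\fix(\sigma):\sigma\in G\}.
\]
This is a divisor of $\deg(f)$. We shall establish the following finiteness theorem.

\begin{thm}\label{t:main}
There are only finitely many $N$ such that $|F(N)|$ is a $k$th power for some $k\nmid\kappa(f)$. Furthermore:
\begin{itemize}
\item[(i)] if $\deg(f)$ is odd, then $|F(N)|$ is a square for only finitely many $N$;
\item[(ii)] if $f$ is irreducible of degree at least $3$ and $G$ is doubly transitive on its roots, then for every large $N$ some prime divides $F(N)$ exactly once.
\end{itemize}
\end{thm}

Part (ii) rules out perfect powers of every exponent, and it applies to any polynomial of degree $d\geq 3$ with Galois group $S_d$. Some condition on $k$ is needed, since $f=X(X+1)$ has $\kappa(f)=2$ and $F(N)=(N+1)N!^2$. For irreducible $f$ we expect finiteness even when $k\geq 2$ divides $\kappa(f)$, but we have not proved this in general. In particular, we do not settle the case of squares when $f=X^4+1$.

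For $f=X$ the question is answered by Bertrand's postulate, and Erd\H{o}s and Selfridge \cite{ES} dealt with arbitrary blocks of consecutive positive integers. Cilleruelo \cite{C} proved that $(1^2+1)\cdots(N^2+1)$ is a square only for $N=3$, as conjectured by Amdeberhan, Medina and Moll \cite{AMM}. Subsequent work has treated other quadratics, together with special reducible polynomials such as $X^3+1$ in \cite{GK} and $X^\ell+1$, for primes $\ell\geq5$, in \cite{ZW}. General irreducible polynomials were considered by Cilleruelo, Luca, Quir\'os and Shparlinski \cite{CLQS}, who used the square sieve to show that $F(N)$ is a square for at most $x^{11/12+o(1)}$ integers $N\leq x$. We are not aware of a published proof that $|F(N)|$ is a square only finitely often, for any irreducible $f$ of degree at least $3$.

A natural line of attack is through large prime factors of $F(N)$. For irreducible $f$ of degree at least $2$, Lee \cite{Lee} has recently shown that a positive proportion of the values $f(n)$ have a prime factor exceeding $n^{1+c}$, for some $c>0$. (See \cite[Remark~1.2]{Lee} for independent work of Hu.) However, such a prime could divide two of the factors of $F(N)$, or divide one of them twice. We shall work instead with primes that are slightly smaller than $N$.

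This approach yields many primes with a known exponent, and it allows the product to start elsewhere. Put
\[
F(M,N)=\prod_{M<n\leq M+N}f(n),
\]
so that $F(N)=F(0,N)$.

\begin{thm}\label{t:shift}
Let $A\geq 1$ and $\ve>0$, and let $N$ be sufficiently large in terms of $f$, $A$ and $\ve$. Let $M\in\ZZ$ with $|M|\leq N^A$, and assume that $M=0$ if $f$ has a rational root. If
\[
F(M,N)=by^k
\]
for $b,y\in\ZZ$ and a positive integer $k\nmid\kappa(f)$, then $\log|b|\geq N^{1-\ve}$.
\end{thm}

If $f$ is even and has no rational root, then $F(-N-1,2N+1)=f(0)F(N)^2$. For such $f$ it follows that $\kappa(f)$ can be replaced by $\frac12\kappa(f)$ in Theorem~\ref{t:main}. Thus there are only finitely many perfect powers when $f=X^4+2$, for example.

\medskip
To describe the proof, suppose that $f$ is irreducible and that $N-H<p\leq N$, where $H=N^{1-\eta}$ for a small $\eta>0$. The exponent of $p$ in $F(N)$ is the number of roots of $f$ modulo $p$, unless $p\mid f(n)$ for some $n\leq H$, or $p^2\mid f(n)$ for some $n\leq N$. The first kind of exception trivially occurs for $O(H)$ primes, but this is useless since only about $H/\log N$ primes are available. What is needed is local information about the roots of $f$ to prime moduli. The equidistribution theorems of Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{Toth} concern quadratic polynomials. For our purposes an upper bound is enough, and we obtain one in every degree.

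\begin{thm}\label{t:roots}
Let $g\in\ZZ[X]$ be irreducible over $\QQ$, of degree $d\geq 2$. Let $e\in\NN$, $A\geq 1$ and $\eta>0$. There exists $\delta=\delta(d,e,A,\eta)>0$ such that
\[
\#\left\{x-H<p\leq x:
\begin{array}{l}
p^e\mid g(n)\text{ for some $n\in\ZZ$}\\
\text{with }|n-M|\leq x^{e-\eta}
\end{array}
\right\}\ll_{g,e,A,\eta}Hx^{-\delta},
\]
whenever $x^{1-1/(2d)}\leq H\leq x/2$ and $|M|\leq x^A$.
\end{thm}

We prove this by writing $p$, up to a bounded factor, as the norm of $t-\gamma$, where $t\in\ZZ$ and $\gamma$ is an algebraic integer. For fixed $\gamma$ the root $n$ is then given by a polynomial in $t$ with a large denominator $D$. Parametrisations of this kind go back to Hooley \cite{Hooley} and Heath-Brown \cite{HB} for $X^3+2$. We use the version due to Lee \cite[Lemma~3.1]{Lee}, extended to prime powers. The range of $t$ is very short compared with $D$, and we have no control over the factorisation of $D$. We therefore avoid exponential sums and use a determinant, in the spirit of Bombieri and Pila \cite{BP}. The point is that our determinant can be given as many small columns as we please, while its denominator divides a fixed power of $D$. A related phenomenon for modular inverses underlies the heuristic lattice algorithm of Xu, Sarkar, Hu, Wang and Pan \cite{Xu} for the modular inversion hidden number problem.

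Theorem~\ref{t:roots} also bears on a problem of Matsusaka and Seki \cite[\S 6]{MS} about the divisibility of $g(n)$ by the $n$th prime. They treat polynomials whose irreducible factors have degree at most $2$. We give a power-saving bound for all non-zero polynomials in Corollary~\ref{c:pi}.

\section{Primes just below the length of the product}

In this section we assume Theorem~\ref{t:roots} and derive the other results from it. Throughout the paper $p$ denotes a prime and $v_p$ is the $p$-adic valuation.

\subsection{The exponent of a typical prime}

Write $\rho_f(p)$ for the number of roots of $f$ in $\FF_p$, counted with multiplicity. We only use this notation when $p$ is large in terms of $f$.

\begin{lem}\label{l:val}
Let $A\geq1$ and $0<\eta\leq 1/(2\deg(f))$. There exists $\delta>0$, depending only on $f$, $A$ and $\eta$, with the following property. If $M$ is as in Theorem~\ref{t:shift}, then
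\[
v_p(F(M,N))=\rho_f(p)
\]
for all but $O_{f,A,\eta}(N^{1-\eta-\delta})$ primes in the interval $(N-N^{1-\eta},N]$.
\end{lem}

\begin{proof}
Put $H=N^{1-\eta}$. We may assume that $N$ is large, so that $H\leq N/2$ and the primes in question do not divide the leading coefficient of $f$. Both sides of the desired identity are additive with respect to factorisations of $f$. Hence it suffices to treat a single primitive irreducible factor $g$ of $f$, which we may take to be separable modulo $p$.

The interval $(M+N-p,M+N]$ is a complete set of residues modulo $p$, and so it contains exactly $\rho_g(p)$ integers $n$ with $p\mid g(n)$. Since $0\leq N-p<H$, we deduce that
\[
\sum_{M<n\leq M+N}v_p(g(n))=\rho_g(p),
\]
unless
\begin{itemize}
\item[(a)] $p\mid g(n)$ for some $n\in(M,M+H]$, or
\item[(b)] $p^2\mid g(n)$ for some $n\in(M,M+N]$.
\end{itemize}

If $g$ is linear, then $M=0$. In this case $0<|g(n)|\ll n$ for all $n\geq 1$, and neither (a) nor (b) can occur for large $N$. If $\deg(g)\geq2$, then $H\geq N^{1-1/(2\deg(g))}$ and we can apply Theorem~\ref{t:roots} with $x=N$. We take $e=1$ for (a) and $e=2$ for (b), noting that $N\leq N^{2-\eta}$. Each case accounts for $O(HN^{-\delta})$ primes.
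\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:shift}}

We need the Chebotarev density theorem in short intervals. The following lower bound is contained in the asymptotic formula of Balog and Ono \cite{BO}.

\begin{lem}\label{l:cheb}
Let $G$ be the Galois group of a finite Galois extension of $\QQ$. There exists $\eta_0>0$, depending only on the extension, such that the following holds for any $\sigma\in G$ and any fixed $\eta\in(0,\eta_0]$. For all large $x$, the interval $(x-x^{1-\eta},x]$ contains $\gg x^{1-\eta}/\log x$ primes whose Frobenius class contains $\sigma$.
\end{lem}

Apply this to the splitting field of $f$, and let
\[
\eta=\min\left\{\eta_0,\frac{1}{2\deg(f)},\frac{\ve}{2}\right\}.
\]
If $p$ is large and its Frobenius class contains $\sigma$, then $\rho_f(p)=\fix(\sigma)$. The exceptional set in Lemma~\ref{l:val} is negligible compared with the set of primes in Lemma~\ref{l:cheb}. Hence, for every $\sigma\in G$ and all large $N$, we have
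\begin{equation}\label{e:many}
\#\{N/2<p\leq N: v_p(F(M,N))=\fix(\sigma)\}\gg\frac{N^{1-\eta}}{\log N}.
\end{equation}

Now suppose that $F(M,N)=by^k$ with $k\nmid\kappa(f)$, and choose $\sigma$ such that $k\nmid\fix(\sigma)$. Every prime counted in \eqref{e:many} divides $b$, which is non-zero. Thus $\log|b|\gg N^{1-\ve/2}$, with an implied constant that is independent of $k$ and $M$. This proves Theorem~\ref{t:shift}.

The first assertion of Theorem~\ref{t:main} is the case $M=0$ and $b=\pm1$, and part (i) follows since $\kappa(f)\mid\deg(f)$. In part (ii) the stabiliser of a root acts transitively on the other roots, of which there are at least two. By Jordan's theorem, some element of the stabiliser fixes none of them. This element has $\fix(\sigma)=1$, and (ii) follows from \eqref{e:many}.

\subsection{Divisibility by the $n$th prime}

We record one further consequence of Theorem~\ref{t:roots}, in which $\pi$ denotes the prime counting function.

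\begin{cor}\label{c:pi}
For any non-zero $g\in\ZZ[X]$ there exists $\delta>0$ such that
\[
\#\{p\leq x: p\mid g(\pi(p))\}\ll_g x^{1-\delta}.
\]
\end{cor}

\begin{proof}
We may assume that $g$ is irreducible, of degree $d\geq1$. If $d=1$, then $0<|g(\pi(p))|<p$ for large $p$. If $d\geq2$, let $z$ be large and put $H=z^{1-1/(2d)}$. Then $|\pi(p)-\pi(z)|\leq H$ for $p\in(z-H,z]$. Theorem~\ref{t:roots}, with $e=A=1$, $\eta=1/(2d)$ and $M=\pi(z)$, shows that this interval contributes $O(Hz^{-\delta})$ primes, where we may take $\delta<1$. We cover $(x/2,x]$ by $O(x^{1/(2d)})$ such intervals and sum dyadically.
\end{proof}

\section{Roots of polynomial congruences}\label{s:roots}

We now prove Theorem~\ref{t:roots}, assuming a determinant estimate that is postponed to Section~\ref{s:det}. Implied constants in this section may depend on $g$, $e$, $A$ and $\eta$, and on $\ve$ where it appears. We take $x$ to be large in terms of these parameters.

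If $a$ is the leading coefficient of $g$, then $g^*(X)=a^{d-1}g(X/a)$ is monic with integer coefficients, and $p^e\mid g(n)$ implies that $p^e\mid g^*(an)$. On replacing $(g,M,A,\eta)$ by $(g^*,aM,A+1,\eta/2)$, we may therefore assume that $g$ is monic.

\subsection{Parametrising the roots}

Let $\theta$ be a root of $g$, let $K=\QQ(\theta)$ and $\cO=\ZZ[\theta]$, and write $\Nm$ for the norm from $K$ to $\QQ$. Put
\[
B=x^{1/d},\qquad r=de.
\]
For $\bv=(v_1,\dots,v_{d-1})\in\ZZ^{d-1}$, with sup norm $|\bv|$, we set
\[
\gamma_\bv=v_1\theta+\dots+v_{d-1}\theta^{d-1},\qquad
\Phi_\bv(X)=\Nm(X-\gamma_\bv).
\]
Thus $\Phi_\bv\in\ZZ[X]$ is monic of degree $d$. Let $I(\bv)$ be the determinant of the matrix that expresses $1,\gamma_\bv,\dots,\gamma_\bv^{d-1}$ in terms of $1,\theta,\dots,\theta^{d-1}$. It is a form of degree $d(d-1)/2$ with integer coefficients, and $I(1,0,\dots,0)=1$. If $I(\bv)\neq0$, then $\Phi_\bv$ is irreducible and
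\begin{equation}\label{e:index}
|I(\bv)|=[\cO:\ZZ[\gamma_\bv]].
\end{equation}
When $e=1$ the next two lemmas are essentially \cite[Lemma~3.1]{Lee}.

\begin{lem}\label{l:norm}
Let $x/2<p\leq x$ and suppose that $p\mid g(n)$. Then there exist $t,j\in\ZZ$ and $\bv\in\ZZ^{d-1}$, with $|t|,|\bv|\leq B$ and $0<|j|\ll1$, such that
\begin{equation}\label{e:param}
\Phi_\bv(t)=jp,\qquad t\equiv v_1n+\dots+v_{d-1}n^{d-1}\bmod p.
\end{equation}
\end{lem}

\begin{proof}
There is a surjective ring homomorphism $\cO\to\FF_p$ with $\theta\mapsto n$. Since $(\lfloor B\rfloor+1)^d>p$, the pigeonhole principle produces a non-zero element $\alpha=t-\gamma_\bv$ of its kernel with $|t|,|\bv|\leq B$. This gives the congruence. Moreover, $p$ divides $[\cO:\alpha\cO]=|\Nm(\alpha)|$, and $0<|\Nm(\alpha)|\ll B^d<2p$.
\end{proof}

\begin{lem}\label{l:h}
Let $|\bv|\leq B$ with $I(\bv)\neq0$. There exist $D\in\NN$ and $h\in\QQ[X]$, depending only on $g$, $e$ and $\bv$, such that:
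\begin{itemize}
\item[(i)] $\deg(h)<r$, $Dh\in\ZZ[X]$ and $h(\gamma_\bv)=\theta$;
\item[(ii)] $D$ and the coefficients of $Dh$ are $O(x^{r^2})$;
\item[(iii)] if $p^e\mid g(n)$ and \eqref{e:param} holds, then $p^e\mid D(n-h(t))$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\gamma=\gamma_\bv$. The substitution $X\mapsto\gamma+Z$ defines a $\QQ$-linear map from the rational polynomials of degree less than $r$ to $K[Z]/(Z^e)$. A polynomial in the kernel vanishes to order at least $e$ at $\gamma$. It is therefore divisible by $\Phi_\bv^e$, and so it is zero. Both spaces have dimension $r$, whence the map is bijective. Let $h$ be the preimage of $\theta$.

With respect to the bases $\{X^i\}$ and $\{\theta^aZ^b\}$ the map has an integer matrix, in which the column belonging to $X^i$ has entries $O(B^i)$. Its determinant and cofactors are thus $O(B^{r(r-1)/2})$. We take $D$ to be the absolute value of the determinant, and obtain (i) and (ii) from Cramer's rule.

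By construction, the monic polynomial $(X-\gamma)^e$ divides $Dh(X)-D\theta$ in $K[X]$. Both lie in $\cO[X]$, and hence so does the quotient. It follows that
\[
Dh(t)-D\theta\in(t-\gamma)^e\cO.
\]
If $p^e\mid g(n)$, there is a ring homomorphism $\cO\to\ZZ/p^e\ZZ$ with $\theta\mapsto n$. By \eqref{e:param} it sends $t-\gamma$ to a multiple of $p$, which proves (iii).
\end{proof}

For each prime $p$ counted in Theorem~\ref{t:roots}, we fix an integer $n_p$ with
\begin{equation}\label{e:np}
p^e\mid g(n_p),\qquad |n_p-M|\leq x^{e-\eta},
\end{equation}
and then a triple $(j,\bv,t)$ as in Lemma~\ref{l:norm}. We call the resulting triples \emph{selected}. Since $p=\Phi_\bv(t)/j$, it is enough to count the selected triples.

For any integer $u$ the polynomial $I-u$ is non-zero, and so it has $O(B^{d-2})$ integer zeros with $|\bv|\leq B$, uniformly in $u$. The number of selected triples with $|I(\bv)|\leq B^{1/4}$ is therefore
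\begin{equation}\label{e:small}
\ll B^{d-3/4}=x^{1-3/(4d)}\leq Hx^{-1/(4d)}.
\end{equation}
From now on we assume that
\begin{equation}\label{e:large}
|I(\bv)|>B^{1/4}.
\end{equation}

\subsection{Counting on a short segment}

We shall fix $j$ and $\bv$, and show that very few selected triples have $t$ in a given short interval. This rests on the following statement, which makes no reference to primes or to number fields.

\begin{prop}\label{p:det}
Let $r,L\in\NN$, $C\geq1$ and $\lambda>0$. There exists $c=c(r,L,C,\lambda)\geq1$ with the following property. Let $x,T\geq1$ with $T^c\leq x$, and let $D\leq x^C$ be a positive integer. Let $\Psi\in\ZZ[X]$ be monic of degree $r$, and let $h_1\in\QQ[X]$ and $P\in\RR[X]$ satisfy $\deg(h_1)<r$ and $\deg(P)<L$. Let $\cS$ be a set of integers in an interval of length $T$. Suppose that for each $t\in\cS$ there is a number $y_t\in\QQ$ with
\begin{equation}\label{e:arith}
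Dy_t\in\ZZ,\qquad \Psi(t)y_t+h_1(t)\in\ZZ
\end{equation}
and
\begin{equation}\label{e:arch}
|y_t|\leq x^C,\qquad |y_t-P(t)|\leq x^{-\lambda}.
\end{equation}
Then at least one of the following holds:
\begin{itemize}
\item[(i)] $\#\cS\ll_{r,L,C,\lambda,\ve}x^\ve$ for every $\ve>0$;
\item[(ii)] $E(h_1+\Psi W)\in\ZZ[X]$ for some $W\in\QQ[X]$ and some positive integer $E\leq T^c$.
\end{itemize}
\end{prop}

We shall use this with $r=de$ and
\[
C=A+r^2,\qquad L=\lceil 2d(C+\eta)\rceil,\qquad \lambda=\eta/2.
\]
Let $c$ be the corresponding constant, and put
\[
\tau=\frac{1}{8cd^3},\qquad T=\lfloor x^\tau\rfloor.
\]
Then $T^{cd^2}\leq B^{1/8}$, so that in particular $T^c\leq x$ and $T\leq B^{1/2}$. Partition $\ZZ$ into blocks $J$ of $T$ consecutive integers, and define
\[
\cS(j,\bv,J)=\{t\in J:(j,\bv,t)\text{ is selected}\}.
\]

\begin{lem}\label{l:block}
If $\bv$ satisfies \eqref{e:large}, then $\#\cS(j,\bv,J)\ll x^\ve$ for any $\ve>0$.
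\end{lem}

\begin{proof}
Write $\cS=\cS(j,\bv,J)$, which we may assume to be non-empty. Put $\gamma=\gamma_\bv$ and $\Phi=\Phi_\bv$, and let $D,h$ be as in Lemma~\ref{l:h}. For $t\in\cS$, with associated prime $p=\Phi(t)/j$, we set
\[
y_t=\frac{n_p-h(t)}{p^e}.
\]
Lemma~\ref{l:h} shows that $Dy_t\in\ZZ$. Moreover, $\Phi(t)^ey_t+j^eh(t)=j^en_p$. Hence \eqref{e:arith} holds with $\Psi=\Phi^e$ and $h_1=j^eh$. We also have $D\leq x^C$.

To verify \eqref{e:arch}, consider the rational function
\[
R(z)=\frac{j^e(M-h(z))}{\Phi(z)^e}.
\]
Since $p>x/2$, it follows from \eqref{e:np} that
\begin{equation}\label{e:yR}
|y_t-R(t)|=\frac{|n_p-M|}{p^e}\ll x^{-\eta}
\end{equation}
for $t\in\cS$. Fix $t_0\in\cS$. The $d$ conjugates of $t_0-\gamma$ are all $O(B)$, and their product has modulus at least $B^d/2$. Thus each of them has modulus at least $2c_1B$, for a suitable constant $c_1\in(0,1)$. On the complex disc $|z-t_0|\leq c_1B$ we therefore have $|\Phi(z)|^e\gg B^r$, while $|h(z)|\ll x^{r^2}B^{r-1}$. Hence $R$ is holomorphic on this disc and satisfies
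\[
R(z)\ll x^A+x^{r^2}\ll x^{C-1}.
\]
In view of \eqref{e:yR}, this gives $|y_t|\leq x^C$.

Let $P\in\RR[X]$ be the Taylor polynomial of $R$ at $t_0$ of order $L-1$. For $t\in\cS$ we have $|t-t_0|\leq B^{1/2}$, and Cauchy's inequalities yield
\[
R(t)-P(t)\ll x^{C-1}B^{-L/2}\leq x^{-\eta}.
\]
Together with \eqref{e:yR}, this shows that $|y_t-P(t)|\leq x^{-\eta/2}$. All the hypotheses of Proposition~\ref{p:det} are now met.

It remains to exclude alternative (ii). Suppose that $E(j^eh+\Phi^eW)\in\ZZ[X]$, with $1\leq E\leq T^c$. Evaluating at $\gamma$, where $\Phi$ vanishes and $h$ takes the value $\theta$, we find that $Ej^e\theta\in\ZZ[\gamma]$. Thus $(Ej^e)^{d-1}\cO\subset\ZZ[\gamma]$, and \eqref{e:index} gives
\[
|I(\bv)|\leq|Ej^e|^{d(d-1)}\ll T^{cd^2}\leq B^{1/8}.
\]
This contradicts \eqref{e:large} for large $x$.
\end{proof}

\subsection{Proof of Theorem \ref{t:roots}}

We next count the segments that contribute.

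\begin{lem}\label{l:count}
For any $\ve>0$, there are $O(Hx^\ve/T)$ choices of $(j,\bv,J)$ such that \eqref{e:large} holds and $\cS(j,\bv,J)$ is non-empty.
\end{lem}

\begin{proof}
We may fix $j$, since it takes $O(1)$ values. Let $t_0\in\cS(j,\bv,J)$. Then $\Phi_\bv(t_0)=jx+O(H)$, and for every $t\in J$ we have
\[
\Phi_\bv(t)-\Phi_\bv(t_0)\ll TB^{d-1}\leq B^{d-1/2}\leq H.
\]
Thus the pair $(\bv,J)$ gives rise to $T$ non-zero elements $\alpha=t-\gamma_\bv\in\cO$, whose conjugates are all $O(B)$ and whose norms are $jx+O(H)$. Distinct pairs give disjoint sets of elements.

There are $O(H)$ possibilities for $\Nm(\alpha)$, each of size $O(x)$. For each one, the divisor bound leaves $O(x^{\ve/2})$ possibilities for the ideal generated by $\alpha$ in the ring of integers of $K$. The conjugates of $\alpha$ are $\ll B$ and $\gg B^{1-d}$ in modulus. By Dirichlet's unit theorem, a given ideal has $O((\log x)^{d-1})$ generators of this kind. Hence there are $O(Hx^\ve)$ elements $\alpha$ in all, and the lemma follows.
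\end{proof}

On combining \eqref{e:small} with Lemmas~\ref{l:block} and \ref{l:count}, we find that the number of selected triples is
\[
\ll Hx^{-1/(4d)}+Hx^{2\ve-\tau}.
\]
We take $\ve=\tau/4$ and obtain Theorem~\ref{t:roots} with $\delta=\tau/2$.

\section{The determinant estimate}\label{s:det}

It remains to prove Proposition~\ref{p:det}. Implied constants may now depend on $r,L,C,\lambda$ and $\ve$. Choose an integer $m>r$ with
\begin{equation}\label{e:m}
\lambda m\geq Cr+2,
\end{equation}
and put $s=2m+L$ and $c=s^2$.

We may assume that $x>s!$ and $\#\cS\geq s+m$, since alternative (i) is trivial otherwise. The hypotheses and the conclusions are unaffected by an integer translation of the variable. Hence we may also assume that $\cS\subset[0,T]$. To each $t\in\cS$ we attach the row vector
\[
\mathbf{r}_t=\left(1,t,\dots,t^{m+L-1},\,y_t,ty_t,\dots,t^{m-1}y_t\right)\in\QQ^s.
\]

\begin{lem}\label{l:rank}
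The vectors $\mathbf{r}_t$, for $t\in\cS$, span a proper subspace of $\QQ^s$.
\end{lem}

\begin{proof}
Let $\Delta$ be the determinant formed from any $s$ of these vectors. We must show that $\Delta=0$. Observe that $\Delta$ is unchanged if we add to one of its last $m$ columns the values of any real polynomial in $t$ of degree less than $m+L$.

We first bound the size of $\Delta$. For $0\leq i<m$ the polynomial $X^iP(X)$ has degree less than $m+L$, and so we may replace the column $t^iy_t$ by $t^i(y_t-P(t))$. By \eqref{e:arch}, the entries in the last $m$ columns are then at most $T^sx^{-\lambda}$ in modulus. The other entries are at most $T^s$, whence
\begin{equation}\label{e:upper}
|\Delta|\leq s!\,T^{s^2}x^{-\lambda m}\leq s!\,x^{1-\lambda m}.
\end{equation}

We next bound the denominator of $\Delta$, starting again from the original matrix. The polynomials
\[
1,\ X,\ \dots,\ X^{r-1},\ \Psi,\ X\Psi,\ \dots,\ X^{m-r-1}\Psi
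\]
are monic, of degrees $0,1,\dots,m-1$. Without altering $\Delta$, we may therefore take its last $m$ columns to be
\[
t^iy_t\quad(0\leq i<r)\qquad\text{and}\qquad t^i\Psi(t)y_t\quad(0\leq i<m-r).
\]
For $i<m-r$ the polynomial $X^ih_1(X)$ has degree less than $m$. Thus the columns of the second kind may be replaced by $t^i(\Psi(t)y_t+h_1(t))$. It now follows from \eqref{e:arith} that all but $r$ of the columns have integer entries, and that the remaining $r$ columns have entries in $D^{-1}\ZZ$. Hence $D^r\Delta\in\ZZ$.

On the other hand, \eqref{e:m} and \eqref{e:upper} give
\[
|D^r\Delta|\leq s!\,x^{Cr+1-\lambda m}\leq s!/x<1.
\]
Thus $\Delta=0$.
\end{proof}

Put $w_t=Dy_t\in\ZZ$. The matrix with rows
\[
\left(1,t,\dots,t^{m+L-1},\,w_t,tw_t,\dots,t^{m-1}w_t\right)\qquad(t\in\cS)
\]
has integer entries of modulus at most $x^{2C+1}$. Its rank is less than $s$, by Lemma~\ref{l:rank}. It therefore annihilates a non-zero integer vector whose non-zero entries are minors, up to sign. This provides $U,V\in\ZZ[X]$, not both zero, with $\deg(U)<m$, $\deg(V)<m+L$ and coefficients of size $x^{O(1)}$, such that
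\[
U(t)w_t=V(t)\qquad(t\in\cS).
\]
Since $\#\cS\geq m+L$, we cannot have $U=0$.

Divide $U$ and $V$ by their greatest common divisor in $\QQ[X]$, normalised to be a primitive integer polynomial. By Gauss's lemma we obtain $U_1,V_1\in\ZZ[X]$ that are coprime in $\QQ[X]$. Their coefficients are still of size $x^{O(1)}$, by the standard bound for the height of a factor of an integer polynomial. Let $\cS'$ be the set of $t\in\cS$ with $U(t)\neq0$. Then $\#\cS'>\#\cS-m\geq s$, and
\begin{equation}\label{e:curve}
U_1(t)w_t=V_1(t)\qquad(t\in\cS').
\end{equation}

Suppose first that $U_1$ is not constant. The resultant of $U_1$ and $V_1$ is then a non-zero integer of size $x^{O(1)}$, which belongs to the ideal $(U_1,V_1)$ of $\ZZ[X]$. By \eqref{e:curve}, it is divisible by $U_1(t)$ for every $t\in\cS'$. The divisor bound leaves $O(x^\ve)$ possibilities for $U_1(t)$, each of which arises from fewer than $m$ values of $t$. Hence $\#\cS\ll x^\ve$, which is alternative (i).

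Suppose finally that $U_1$ is constant. Then $y_t=W(t)$ for $t\in\cS'$, where $W=V_1/(DU_1)\in\QQ[X]$. The polynomial $Q=h_1+\Psi W$ has degree less than $r+m+L$, and so less than $s$. By \eqref{e:arith}, it takes integer values on $\cS'$. Choose $t_1<\dots<t_s$ in $\cS'$ and let
\[
E=\prod_{1\leq a<b\leq s}(t_b-t_a)\leq T^{s^2}=T^c.
\]
The coefficients of $Q$ are determined by the integers $Q(t_1),\dots,Q(t_s)$ through a Vandermonde system with determinant $E$. Cramer's rule shows that $EQ\in\ZZ[X]$, which is alternative (ii). This proves Proposition~\ref{p:det}.

\begin{thebibliography}{99}

\bibitem{AMM}
T. Amdeberhan, L. A. Medina and V. H. Moll, Arithmetical properties of a sequence arising from an arctangent sum. \emph{J. Number Theory} \textbf{128} (2008), 1807--1846.

\bibitem{BO}
A. Balog and K. Ono, The Chebotarev density theorem in short intervals and some questions of Serre. \emph{J. Number Theory} \textbf{91} (2001), 356--371.

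\bibitem{BP}
E. Bombieri and J. Pila, The number of integral points on arcs and ovals. \emph{Duke Math. J.} \textbf{59} (1989), 337--357.

\bibitem{C}
J. Cilleruelo, Squares in $(1^2+1)\cdots(n^2+1)$. \emph{J. Number Theory} \textbf{128} (2008), 2488--2491.

\bibitem{CLQS}
J. Cilleruelo, F. Luca, A. Quir\'os and I. E. Shparlinski, On squares in polynomial products. \emph{Monatsh. Math.} \textbf{159} (2010), 215--223.

\bibitem{DFI}
W. Duke, J. B. Friedlander and H. Iwaniec, Equidistribution of roots of a quadratic congruence to prime moduli. \emph{Ann. of Math.} \textbf{141} (1995), 423--441.

\bibitem{ES}
P. Erd\H{o}s and J. L. Selfridge, The product of consecutive integers is never a power. \emph{Illinois J. Math.} \textbf{19} (1975), 292--301.

\bibitem{GK}
E. G\"urel and A. U. \"O. Ki\c{s}isel, A note on the products $(1^\mu+1)(2^\mu+1)\cdots(n^\mu+1)$. \emph{J. Number Theory} \textbf{130} (2010), 187--191.

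\bibitem{HB}
D. R. Heath-Brown, The largest prime factor of $X^3+2$. \emph{Proc. London Math. Soc.} \textbf{82} (2001), 554--596.

\bibitem{Hooley}
C. Hooley, On the greatest prime factor of a cubic polynomial. \emph{J. reine angew. Math.} \textbf{303/304} (1978), 21--50.

\bibitem{Lee}
Y. Lee, Explicit bounds for large prime factors of values of irreducible polynomials. Preprint, arXiv:2612.42998.

\bibitem{MS}
T. Matsusaka and S. Seki, Some results on naive transcendence in the ring of integers modulo infinitely large primes. Preprint, arXiv:2604.25566.

\bibitem{Toth}
\'A. T\'oth, Roots of quadratic congruences. \emph{Int. Math. Res. Not.} (2000), 719--739.

\bibitem{Xu}
J. Xu, S. Sarkar, L. Hu, H. Wang and Y. Pan, New results on modular inversion hidden number problem and inversive congruential generator. \emph{Advances in Cryptology -- CRYPTO 2019}, Lecture Notes in Comput. Sci. \textbf{11692}, Springer, 2019, 297--321.

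\bibitem{ZW}
W. Zhang and T. Wang, Powerful numbers in $(1^k+1)(2^k+1)\cdots(n^k+1)$. \emph{J. Number Theory} \textbf{132} (2012), 2630--2635.

\end{thebibliography}

\end{document}
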